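# The Deuring–Heilbronn phenomenon and the Brauer–Siegel theorem for GL(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Deuring–Heilbronn phenomenon, in its classical log-free form, for any two Rankin–Selberg $L$-functions $L(s,\pi\times\pi_1)$ and $L(s,\pi\times\pi_2)$. The result is unconditional, and its constants are absolute and effective. We deduce Tatuzawa's theorem for the family of all cuspidal representations of all ranks. We also deduce a Brauer–Siegel theorem for $\mathrm{GL}(n)$ in which the number field varies. It holds effectively over normal fields of growing degree, and uniformly over all solvable fields.

## 1. Introduction

Let $F$ be a number field of degree $d$ and absolute discriminant $D_F$. Let $\mathcal A(F)$ be the set of unitary cuspidal automorphic representations of $\mathrm{GL}_n(\mathbb A_F)$, for all $n\ge1$. Write $n_\pi$ for the rank of $\pi$ and $C(\pi)$ for its analytic conductor, defined in §2.

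A zero $\beta+i\gamma$ of $L(s,\pi\times\tau)$ gives the real zero $\beta$ of $L(s,\pi\times\tau|\cdot|^{i\gamma})$, and
$$C(\tau|\cdot|^{i\gamma})\le C(\tau)(1+|\gamma|)^{n_\tau d}.\tag{1.1}$$
Our statements about real zeros therefore cover complex zeros as well.

The letters $A,c$ denote positive constants that may change between statements. Unless a dependence is shown, these and all implied constants are absolute and effective. In particular, they do not depend on the field or the ranks.

### Previous results

**Zero repulsion.** Linnik proved that an exceptional zero of a Dirichlet $L$-function repels the other zeros of Dirichlet $L$-functions; see [Bo], and [LMO] for Dedekind zeta functions. In higher rank, Brumley, Thorner and Zaman [BTZ] treated repulsion by the exceptional zero of a quadratic character. Humphries and Thorner [HuT] treated $L(s,\pi\times\tilde\pi)$.

**Bounds for exceptional zeros.** Standard $L$-functions of rank 2 and 3 have no exceptional zeros [HR, Ba]. In rank $n\ge4$ this is open in general. The best general bounds are the following.

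- Brumley [Bru] gave an effective zero-free interval for $L(s,\pi\times\pi')$ whose width is a fixed negative power of $C(\pi)C(\pi')$. The constant depends on $F$ and the ranks.
- Harcos and Thorner [HT1, HT2] proved the theorems of Siegel and Tatuzawa for the $\mathrm{GL}(1)$-twists of a given $L(s,\pi\times\pi')$.
- Thorner [T] used power sums to prove Siegel's bound $1-\beta\gg C(\tau)^{-\varepsilon}$ for $L(s,\pi\times\tau)$, together with the corresponding lower bounds for $L$-values. He deduced generalizations of the Brauer–Siegel theorem. His constant is ineffective and depends on $F,\pi,n_\tau,\varepsilon$.

**Varying the field.** Brauer [Br] proved that $\log\operatorname{Res}_{s=1}\zeta_F(s)=o(\log D_F)$ for normal fields with $d/\log D_F\to0$. Stark [St] made many cases effective. Recent preprints give a zero-free half-plane for all finite-order Hecke $L$-functions; see [Liu] and the work of OpenAI and of Cureton–Thorner cited there. Those results do not cover general cusp forms, and we do not use them.

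### New results

**Theorem 1 (Deuring–Heilbronn phenomenon).** *Let $\pi,\pi_1,\pi_2\in\mathcal A(F)$ have rank at most $n$ and conductor at most $Q$. For $j=1,2$, let $\beta_j\in(0,1)$ be a zero of $L(s,\pi\times\pi_j)$. If $(\pi_1,\beta_1)=(\pi_2,\beta_2)$, assume that this zero is multiple. Then*
$$(1-\beta_1)\,n\log Q\ \ge\ c\,Q^{-An(1-\beta_2)}.$$

No self-duality, functoriality or Ramanujan hypothesis is made. Taking $\pi=\mathbf 1$ gives repulsion between any two standard $L$-functions.

**Theorem 2 (Tatuzawa's theorem in all ranks).** *Let $\pi\in\mathcal A(F)$ and $0<\varepsilon\le1$. There is at most one pair $(\tau,\beta)\in\mathcal A(F)\times\mathbb R$ with*
$$L(\beta,\pi\times\tau)=0,\qquad 1-\beta<c\,\varepsilon^2\big(C(\pi)C(\tau)\big)^{-\varepsilon(n_\pi+n_\tau)}.$$
*If the pair exists, the zero is simple.*

This contains the Siegel-type zero-free regions of [HT1], [HT2] and [T]. The constant is now effective and independent of the field, and there is at most one exception over all ranks together.

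Call an extension $F/F_0$ *solvable* if its normal closure has solvable Galois group over $F_0$.

**Theorem 3 (Siegel's theorem with varying field).** *Let $F/F_0$ be solvable of degree $h$. Let $\pi\in\mathcal A(F)$ have rank $n$ and conductor $C$, and let $\beta\in(0,1)$ be a zero of $L(s,\pi)$.*

*(a) If $1-\beta<c(\log C)^{-5}$, then $L(\beta,\tau)=0$ for some $\tau\in\mathcal A(F_0)$ with $n_\tau\le n$ and $C(\tau)\le C^{A\log(2h)/h}$.*

*(b) In all cases, $1-\beta\ge c(\log C)^{-5}\,C^{-An\log(2h)/h}$.*

*(c) For $\varepsilon>0$ we have $1-\beta\ge c(n,\varepsilon)C^{-\varepsilon}$ with $c(n,\varepsilon)>0$ effective, apart from at most one value of $\beta$. That value depends only on $F_0,n,\varepsilon$.*

Put $\kappa(\pi)=\log C(\pi)/(n_\pi d)$, the logarithm of the root conductor.

**Theorem 4 (Brauer–Siegel theorem for $\mathrm{GL}(n)$).** *With $F/F_0$, $h$, $\pi$, $n$, $C$ as in Theorem 3 and $n\ge2$,*
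$$\frac{\big|\log|L(1,\pi)|\big|}{\log C}\ll n\left(\frac1{\log 2\kappa(\pi)}+\frac{\log 2h}{h}\right).\tag{1.2}$$
*Moreover, let $\pi_i\in\mathcal A(F_i)$ have fixed rank $n\ge2$, with $[F_i:\mathbb Q]/\log C(\pi_i)\to0$. Then*
$$\log|L(1,\pi_i)|=o(\log C(\pi_i))$$
*in each of the following cases:*

*(i) $|\operatorname{Aut}F_i|\to\infty$, for example if the $F_i$ are normal over $\mathbb Q$ and their degrees tend to infinity;*

*(ii) all the $F_i$ are solvable over one fixed number field.*

*In case (i) the convergence is effective.*

To my knowledge all four theorems are new. They do not eliminate exceptional zeros, and they do not give Siegel's bound without exceptions when both $\pi$ and $\tau$ vary. Theorem 4 does not cover general non-solvable fields of bounded degree.

### The method

Friedlander and Iwaniec [FI, §§2 and 5] evaluate a smoothed sum of $(1*\chi)(m)m^{-\beta}$ at an exceptional zero $\beta$ of $L(s,\chi)$. The zero cancels the pole of the Perron kernel, so this sum of nonnegative terms hardly grows. Split primes are then rare, and $\chi$ mimics the Möbius function.

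In §3 we apply this idea to $L(s,\Pi\times\tilde\Pi)$ with $\Pi=\pi\boxplus\pi_1$. The new difficulty is a double pole at $1$. The zero is also double, and a second, integrated sum controls the extra term in the residue. We conclude that the coefficients of $\pi_1$ at large primes are close in mean square to the negatives of those of $\pi$.

Turán's power sum method then gives Theorem 1. This use of power sums is not new; compare [Bo, LMO, T]. The descent in §5 adapts Stark's idea [St]. The estimate in §6 follows ideas of Hecke and of Li [Li].

## 2. Preliminaries

### Standard facts

Let $\pi,\pi'\in\mathcal A(F)$ have rank at most $n$. Put $L(s)=L(s,\pi\times\pi')$, the product over finite places, and $m=dn_\pi n_{\pi'}$. We use the following results of Jacquet–Piatetski-Shapiro–Shalika, Shahidi, Mœglin–Waldspurger, Luo–Rudnick–Sarnak, Müller–Speh and Bushnell–Henniart. They are collected in [HT2, §§1–2] and [TZ, §2].

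**(F1)** The Euler product converges absolutely for $\Re s>1$. The factor at $\mathfrak p$ has at most $n_\pi n_{\pi'}$ inverse roots, each of modulus at most $N\mathfrak p$. There are no zeros in $\Re s\ge1$, and $L(s,\tilde\pi\times\tilde\pi')=\overline{L(\bar s)}$.

**(F2)** If $\pi'=\tilde\pi|\cdot|^{-iu}$ with $u\in\mathbb R$, the only pole of $L$ is a simple pole at $1+iu$, and we put $P(s)=(s-iu)(s-1-iu)$. Otherwise $L$ is entire, and we put $P=1$. The function
$$\xi(s)=P(s)\,q^{s/2}L(s)\prod_{j=1}^m\Gamma_{\mathbb R}(s+\mu_j)$$
is entire of order one, and $\xi(s)=w\,\overline{\xi(1-\bar s)}$ with $|w|=1$. Here $q$ is a positive multiple of $D_F^{n_\pi n_{\pi'}}$, and $\Re\mu_j\ge-1+n^{-2}$.

We have split each $\Gamma_{\mathbb C}(s)$ as $\Gamma_{\mathbb R}(s)\Gamma_{\mathbb R}(s+1)$. Define
$$C(\pi\times\pi')=q\prod_{j=1}^m(|\mu_j|+3),\qquad C(\pi)=C(\pi\times\mathbf 1).$$
This differs from the convention of [HT2] by a factor $e^{O(m)}$. Writing $\operatorname{rd}F=D_F^{1/d}$, we have
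$$m\le\log C(\pi\times\pi'),\qquad \kappa(\pi)\ge1+\log\operatorname{rd}F,\qquad C(\mathbf 1)\le C(\pi)^2.$$

**(F3)** $\log C(\pi\times\pi')\le n_{\pi'}\log C(\pi)+n_\pi\log C(\pi')+O(m)$.

When the representations under discussion have rank at most $n$ and conductor at most $Q$, we put
$$\mathcal L=n\log Q\ge1.$$
Then $m\le\log C(\pi\times\pi')\ll\mathcal L$.

### Positivity

Write $-L'/L(s,\pi\times\pi')=\sum_{\mathfrak n}\Lambda_{\pi\times\pi'}(\mathfrak n)N\mathfrak n^{-s}$. The next lemma is a known strengthening of [HR, Lemma a]. We include a proof.

**Lemma 2.1.** *For each ideal $\mathfrak n$ there are vectors $v_\pi(\mathfrak n)$, $\pi\in\mathcal A(F)$, in a Hilbert space, such that*
$$\Lambda_{\pi\times\tilde\pi'}(\mathfrak n)=\langle v_\pi(\mathfrak n),v_{\pi'}(\mathfrak n)\rangle .$$

*Proof.* We may assume $\mathfrak n=\mathfrak p^k$. By the local Langlands correspondence, $\pi_{\mathfrak p}$ has a parameter $\bigoplus_aV_a\otimes S_a$. Here $V_a$ is a representation of the Weil group, and $S_a$ is the irreducible $a$-dimensional representation of $\mathrm{SL}_2$. By unitarity, $\tilde\pi_{\mathfrak p}$ has parameter $\bigoplus_a\overline{V_a}\otimes S_a$. Rankin–Selberg factors are the factors of tensor products, and
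$$S_a\otimes S_b=\bigoplus_{j=1}^{\min(a,b)}S_{a+b+1-2j},\qquad L(s,V\otimes S_a)=L\big(s+\tfrac{a-1}2,V\big).$$
Let $I$ be the inertia group with its probability Haar measure, and let $\Phi$ be a Frobenius element. The trace of $\Phi^k$ on $V^I$ is $\int_I\operatorname{tr}V(\Phi^kg)\,dg$. The lemma therefore holds in $L^2(I\times\mathbb Z_{\ge1})$ with
$$v_\pi(\mathfrak p^k)(g,j)=(\log N\mathfrak p)^{1/2}\sum_{a\ge j}N\mathfrak p^{-k(a-j)/2}\operatorname{tr}V_a(\Phi^kg).\qquad\square$$

### Sums over zeros

Let $\Omega$ be the multiset consisting of the zeros of $\xi$ and the numbers $-\mu_j$. Counted with multiplicity, every zero of $L$ lies in $\Omega$ or has the form $-\mu_j-2l$ with $l\ge1$.

Hadamard factorization and the functional equation give $\Re\,\xi'/\xi(s)=\sum_{\xi(\rho)=0}\Re\,(s-\rho)^{-1}$. Also $\Gamma_{\mathbb R}'/\Gamma_{\mathbb R}(z)=-1/z+O(\log(|z|+3))$ for $\Re z>0$. Hence, for $1<\sigma\le2$,
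$$\Re\frac{L'}{L}(\sigma)+\Re\frac{P'}{P}(\sigma)=\sum_{\omega\in\Omega}\Re\frac1{\sigma-\omega}+O(\mathcal L).\tag{2.1}$$
Every term of the sum is nonnegative.

**Lemma 2.2.** *For $0<r\le1$,*
$$\sum_{\mathfrak n}\frac{|\Lambda_{\pi\times\pi'}(\mathfrak n)|}{N\mathfrak n^{1+r}}\ll\mathcal L+\frac1r,\qquad \sum_{L(\omega)=0}\frac{r^2}{|1+r-\omega|^2}\ll1+r\mathcal L.$$
*The second sum includes the trivial zeros.*

*Proof.* For $\pi'=\tilde\pi$ the coefficients are nonnegative, and the first bound follows from (2.1). The general case follows from Lemma 2.1 and Cauchy–Schwarz.

Inserting this in (2.1) gives
$$\sum_{\omega\in\Omega}\Re\frac1{1+r-\omega}\ll\mathcal L+\frac1r.\tag{2.2}$$
Each term here is at least $r/|1+r-\omega|^2$. The remaining zeros contribute at most $mr^2\sum_{l\ge1}(2l)^{-2}\ll r\mathcal L$ to the second sum of the lemma. $\square$

The next lemma is de la Vallée Poussin's argument; compare [HuT].

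**Lemma 2.3.** *Suppose that $\pi$ and $\pi_1=\pi|\cdot|^{iu}$ have conductor at most $Q$, where $u\ne0$. If $L(1-\delta,\pi\times\tilde\pi_1)=0$ with $\delta>0$, then $\delta\gg1/\mathcal L$.*

*Proof.* We may assume $\delta\le10^{-3}$. The function $L(s,\pi\times\tilde\pi)$ vanishes at both points $1-\delta\pm iu$. Since $(|u|+3)^{n_\pi d}\le C(\pi)C(\pi_1)$, the twists $\pi|\cdot|^{it}$ with $t\in\{0,u,2u\}$ have conductor $Q^{O(1)}$. For these $t$ and $0<r\le1$, (2.1) gives
$$f(t):=-\Re\frac{L'}{L}(1+r+it,\pi\times\tilde\pi)\le\frac r{r^2+t^2}-\sum_\pm\frac{r+\delta}{(r+\delta)^2+(t\pm u)^2}+O(\mathcal L).$$
If $|u|\le100\delta$, take $r=1000\delta$. Then
$$0\le f(0)\le(0.001-0.0019)/\delta+O(\mathcal L).$$
Otherwise take $r=10\delta$. Then
$$0\le3f(0)+4f(u)+f(2u)\le(0.305-4/11)/\delta+O(\mathcal L).$$
In both cases $1/\delta\ll\mathcal L$. $\square$

We also need Turán's second main theorem [M, Chapter 5]. For complex numbers $z_1,\dots,z_\nu$ of maximum modulus $1$ and an integer $K\ge0$, it gives an integer $k\in(K,K+\nu]$ with
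$$\Big|\sum_j z_j^k\Big|\ge\Big(\frac{\nu}{8e(K+\nu)}\Big)^\nu.$$
If $\nu\le K$, the right side is at least $(16e)^{-K}$. This gives the following form.

**Lemma 2.4.** *For any nonempty list of at most $K$ complex numbers $z_j$, there is an integer $k\in(K,2K]$ with $|\sum_jz_j^k|\ge(\max_j|z_j|/50)^k$.*

## 3. An exceptional zero forces cancellation at large primes

**Proposition 3.1.** *There is an absolute constant $A_0\ge1$ with the following property. Let $\pi,\pi_1$ have rank at most $n$ and conductor at most $Q$. Assume that $\pi_1$ is not of the form $\pi|\cdot|^{iu}$ with $u\neq0$, and that $L(\beta,\pi\times\tilde\pi_1)=0$, where $\beta=1-\delta\ge1/2$. For an integer $J\ge3$ put*
$$Y=A_0J\mathcal L,\qquad\eta=\delta Y+e^{-JY/2}.$$
*Then, for $r\ge1/Y$,*
$$r\sum_{\log N\mathfrak n>2Y}\frac{\|v_\pi(\mathfrak n)+v_{\pi_1}(\mathfrak n)\|^2}{N\mathfrak n^{1+r/2}}\ll\eta.$$
*The implied constant does not depend on $J$.*

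*Proof.* If $\pi_1\ne\pi$, put
$$Z(s)=L(s,\pi\times\tilde\pi)L(s,\pi\times\tilde\pi_1)L(s,\pi_1\times\tilde\pi)L(s,\pi_1\times\tilde\pi_1).$$
If $\pi_1=\pi$, put $Z(s)=L(s,\pi\times\tilde\pi)^2$. In both cases the only pole of $Z$ is a double pole at $1$, and $Z$ vanishes to order at least two at $\beta$.

The coefficient $\Lambda_Z(\mathfrak n)$ of $-Z'/Z$ equals $\|v_\pi(\mathfrak n)+v_{\pi_1}(\mathfrak n)\|^2$ in the first case and half of this in the second. Hence $Z(s)=\sum a(\mathfrak n)N\mathfrak n^{-s}$ with $a(\mathfrak n)\ge0$ and $a((1))=1$.

In this proof, $m$ is the total number of gamma factors of $Z$, and $C_Z$ is the product of the conductors of its factors. Thus $m\le\log C_Z\ll\mathcal L$.

**Step 1: two sums at the zero.** Put
$$T(y)=\sum_{\log N\mathfrak n\le y}a(\mathfrak n)N\mathfrak n^{-\beta}.$$
Let $M=Jm+1$, and let $U$ be a sum of $M$ independent uniform random variables on $[0,1]$. Then $\phi(s):=\mathbb E\,e^{sU}=((e^s-1)/s)^M$. Define
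$$S_0(y)=\mathbb E\,T(y+U),\qquad S_1(y)=\int_{-\infty}^yS_0(x)\,dx.$$
For $y\ge0$ we have
$$1\le T(y)\le S_0(y)\le T(y+M),\qquad S_1(y)\ge y.\tag{3.1}$$
Mellin inversion gives
$$S_j(y)=\frac1{2\pi i}\int_{(2)}Z(\beta+s)\phi(s)e^{ys}\frac{ds}{s^{j+1}}\qquad(j=0,1).$$

We move the contour to $\Re(\beta+s)=\frac12-J$. If $z=\frac12-J+it$, then $1-\bar z=z+2J$. The functional equation, the recurrence for $\Gamma_{\mathbb R}$, and the bound $|Z(z+2J)|\le\zeta(2)^m$ from (F1) give
$$|Z(z)|\le2^mC_Z^J(|t|+J)^{Jm}.$$
The Phragmén–Lindelöf principle then justifies the shift.

On the new line we have $\Re s\le-J$, $|s|\ge(|t|+J)/2$ and $|\phi(s)|\le(2/|s|)^M$. For $y\ge0$, both shifted integrals are therefore bounded by
$$2^mC_Z^J4^Me^{-Jy}\le e^{J(A_0\mathcal L-y)},$$
provided $A_0$ is large enough. We also choose $A_0$ so that $M\le Y$.

The double zero at $\beta$ removes the pole at $s=0$ from both integrands, so the only pole crossed is $s=\delta$. Write
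$$\frac{Z(\beta+s)\phi(s)}s=\frac{b_2}{(s-\delta)^2}+\frac{b_1}{s-\delta}+\cdots,\qquad R(y)=e^{\delta y}(b_2y+b_1),$$
where $b_1,b_2$ are real. For $y\ge Y$ we obtain
$$|S_0(y)-R(y)|\le e^{-JY/2},\qquad\left|S_1(y)-\frac{R(y)}\delta+\frac{b_2e^{\delta y}}{\delta^2}\right|\le e^{-JY/2}.\tag{3.2}$$

**Step 2: the sum hardly grows.** Let $y\ge Y$. By (3.1) and (3.2), we have $R(y)>0$ and $b_2e^{\delta y}\le\delta R(y)$. Hence
$$R'(y)=\delta R(y)+b_2e^{\delta y}\le2\delta R(y),$$
and so $R(y)\le e^{2\delta y}R(Y)$. Also $R(Y)\le2S_0(Y)\le2T(2Y)$. For $2Y\le y\le1/\delta$ it follows that
$$T(2y)-T(2Y)\le S_0(2y)-S_0(Y)\ll(\delta y+e^{-JY/2})\,T(2Y).\tag{3.3}$$

**Step 3: passing to prime powers.** For $y\ge 2Y$ put
$$G(y)=\sum_{2Y<\log N\mathfrak m\le y}\frac{\Lambda_Z(\mathfrak m)}{N\mathfrak m}.$$
The identity $a(\mathfrak n)\log N\mathfrak n=\sum_{\mathfrak m\mathfrak l=\mathfrak n}\Lambda_Z(\mathfrak m)a(\mathfrak l)$ and positivity give
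$$G(y)\,T(2Y)\le2y\,\big(T(2y)-T(2Y)\big).$$
By (3.3), $G(y)\ll\eta y^2/Y$ when $y\le1/\delta$. When $y>1/\delta$, Lemma 2.2 with parameter $1/y$ gives $G(y)\ll y\le\delta y^2$, so the same bound holds. Finally, partial summation gives
$$r\sum_{\log N\mathfrak m>2Y}\frac{\Lambda_Z(\mathfrak m)}{N\mathfrak m^{1+r/2}}=\frac{r^2}2\int_{2Y}^\infty G(y)e^{-ry/2}\,dy\ll\frac\eta{rY}\le\eta.\qquad\square$$

## 4. Zero repulsion

### Proof of Theorem 1

Replace $\pi_1,\pi_2$ by their contragredients, so that $L(\beta_j,\pi\times\tilde\pi_j)=0$. Put $\delta_j=1-\beta_j$. We may assume that $\delta_1\mathcal L$ is smaller than a suitable absolute constant, since otherwise there is nothing to prove. By Lemma 2.3, Proposition 3.1 then applies to $\pi,\pi_1,\beta_1$.

We use its notation $J,Y,\eta$ and choose $J$ at the end. No constant introduced before that choice depends on $J$.

**Step 1: an entire function vanishing at $\beta_2$.** Put
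$$H(s)=L(s,\pi\times\tilde\pi_2)L(s,\pi_1\times\tilde\pi_2).$$
The coefficients of $-H'/H$ are
$$\Lambda_H(\mathfrak n)=\langle v_\pi(\mathfrak n)+v_{\pi_1}(\mathfrak n),v_{\pi_2}(\mathfrak n)\rangle.\tag{4.1}$$
A factor of $H$ has a pole at $1+iu$ only if $\pi_2$ is $\pi|\cdot|^{iu}$ or $\pi_1|\cdot|^{iu}$. The other factor then vanishes at $\beta_1+iu$. Both factors have a pole only if $\pi_1=\pi$.

Let $\nu\in\{0,1,2\}$ be the number of factors with a pole, and take $u=0$ if $\nu=0$. Then
$$H^*(s)=H(s)\left(\frac{s-1-iu}{s-\beta_1-iu}\right)^\nu$$
is entire of order at most one.

We claim that $H^*(\beta_2)=0$. This is clear unless $\nu>0$, $u=0$ and $\beta_1=\beta_2$. In that situation there are two cases.

- If $\pi_2=\pi_1$, the zero is multiple by hypothesis, so $H$ vanishes to order at least $2\nu$.
- If $\pi_2=\pi\neq\pi_1$, then $\nu=1$ and both factors of $H$ vanish at $\beta_2$.

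The claim holds in both cases.

**Step 2: a large power sum.** Put
$$r=\max(\delta_2,1/Y)\le1,\qquad W=rY,$$
so that $1\le W\le Y$. For each zero $\omega$ of $H^*$ let $z_\omega=r/(1+r-\omega)$. Then $z_{\beta_2}\ge1/2$, and Lemma 2.2 gives $\sum_\omega|z_\omega|^2\ll W$.

Let $K=\lceil A_1W\rceil$, with $A_1$ a sufficiently large absolute constant. At most $K$ zeros have $|z_\omega|\ge1/200$, and we apply Lemma 2.4 to these. For $k>K$, the other zeros contribute $O(W200^{-k})$ to the $k$-th power sum. Since $2^k\ge A_1W$, there is $k\in(K,2K]$ with
$$\Big|\sum_\omega z_\omega^k\Big|\ge\tfrac12\,100^{-k}.\tag{4.2}$$

**Step 3: an upper bound.** Differentiate the partial fraction expansion of $(H^*)'/H^*$ exactly $k-1$ times at $1+r$. This gives
$$\sum_\omega z_\omega^k=-\sum_{\mathfrak n}\Lambda_H(\mathfrak n)w_k(\mathfrak n)+\nu r^k\big((r-iu)^{-k}-(r+\delta_1-iu)^{-k}\big),$$
where
$$w_k(\mathfrak n)=\frac r{N\mathfrak n^{1+r}}\cdot\frac{(r\log N\mathfrak n)^{k-1}}{(k-1)!}.$$
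The term involving $\nu$ has modulus at most $2k\delta_1/r\le2k\eta$.

If $\log N\mathfrak n\le2Y$, the second factor of $w_k(\mathfrak n)$ is at most $(2eW/(k-1))^{k-1}\le200^{1-k}$. By Lemma 2.2 these ideals contribute $O(W200^{-k})$. This is at most $\frac14100^{-k}$ when $A_1$ is large.

For the remaining ideals we use $w_k(\mathfrak n)\le2^krN\mathfrak n^{-1-r/2}$, which follows from $(x/2)^{k-1}/(k-1)!\le e^{x/2}$. By (4.1) and Cauchy–Schwarz, they contribute at most
$$2^k\Bigg(r\sum_{\log N\mathfrak n>2Y}\frac{\|v_\pi(\mathfrak n)+v_{\pi_1}(\mathfrak n)\|^2}{N\mathfrak n^{1+r/2}}\Bigg)^{1/2}\Bigg(r\sum_{\mathfrak n}\frac{\|v_{\pi_2}(\mathfrak n)\|^2}{N\mathfrak n^{1+r/2}}\Bigg)^{1/2}\ll2^k(\eta W)^{1/2}.$$
The last inequality uses Proposition 3.1 and Lemma 2.2.

**Step 4: conclusion.** Comparison with (4.2) gives
$$100^{-k}\ll2^k(\eta W)^{1/2}+k\eta.$$
Since $k\ll W$, there is an absolute constant $A_2>0$, independent of $J$, such that
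$$\delta_1Y+e^{-JY/2}=\eta\ge e^{-A_2W}.$$
Now choose $J=\lceil2A_2\rceil+3$. Since $W\le Y$, we have $e^{-JY/2}\le\frac12e^{-A_2W}$. Therefore
$$\delta_1Y\ge\tfrac12e^{-A_2W}\ge\tfrac12e^{-A_2}e^{-A_2\delta_2Y}.$$
As $Y$ is an absolute constant times $n\log Q$, this proves the theorem. $\square$

**Corollary 4.1.** *(a) Under the hypotheses of Theorem 1, $\max(1-\beta_1,1-\beta_2)\ge c/(n\log Q)$.*

*(b) If $\pi,\pi_1$ have rank at most $n$ and conductor at most $Q$, every real zero $\beta$ of $L(s,\pi\times\pi_1)$ satisfies $1-\beta\ge Q^{-An}$.*

*Proof.* Part (a) is immediate from Theorem 1. In (b) we may assume $\beta>1/2$. If $\xi(\beta)\neq0$, then $\beta=-\mu_j$ for some $j$, so $1-\beta\ge n^{-2}$. If $\xi(\beta)=0$, the functional equation shows that $1-\beta$ is another zero of $L(s,\pi\times\pi_1)$. Apply Theorem 1 with $\pi_2=\pi_1$, $\beta_1=\beta$ and $\beta_2=1-\beta$. $\square$

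These bounds have the shapes of those of Landau and Brumley. What matters in §5 is that their constants do not depend on the field.

### Proof of Theorem 2

Write $c_1$ for the constant to be chosen in the statement. Suppose that $(\tau_1,\beta_1)$ and $(\tau_2,\beta_2)$ are two such pairs, or one pair with a multiple zero listed twice. Put
$$\mathcal L_j=(n_\pi+n_{\tau_j})\log\big(C(\pi)C(\tau_j)\big),$$
and order the pairs so that $\mathcal L_1\ge\mathcal L_2$.

Let $n$ and $Q$ be the largest rank and the largest conductor among $\pi,\tau_1,\tau_2$. Then $\mathcal L=n\log Q\le\mathcal L_1\mathcal L_2$. From $1-\beta_j<c_1\varepsilon^2e^{-\varepsilon\mathcal L_j}$ we get
$$(1-\beta_2)\mathcal L\le c_1\varepsilon\mathcal L_1,\qquad(1-\beta_1)\mathcal L\le c_1(\varepsilon\mathcal L_1)^2e^{-\varepsilon\mathcal L_1}\le3c_1e^{-\varepsilon\mathcal L_1/2}.$$
Theorem 1 now gives $3c_1e^{-\varepsilon\mathcal L_1/2}\ge c\,e^{-Ac_1\varepsilon\mathcal L_1}$. This is false if $c_1<\min(c/3,1/(2A))$. $\square$

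## 5. Descent of exceptional zeros

### One cyclic step

Let $E'/E$ be cyclic of prime degree $\ell$, and let $\chi$ run over the $\ell$ associated Hecke characters of $E$. We use the following results of Arthur and Clozel [AC, Chapter 3, Theorems 4.2 and 5.1].

- Each $\tau\in\mathcal A(E)$ has a base change $\tau_{E'}$. It is either cuspidal or the isobaric sum of the $\ell$ Galois conjugates of an element of $\mathcal A(E')$.
- We have $L(s,\tau_{E'})=\prod_\chi L(s,\tau\otimes\chi)$, with matching gamma factors and conductors. All the twists $\tau\otimes\chi$ have the same base change.
- Every Galois-invariant element of $\mathcal A(E')$ is the base change of an element of $\mathcal A(E)$.

**Lemma 5.1.** *Let $0<\beta<1$.*

*(a) If $\tau\in\mathcal A(E)$ and $L(\beta,\tau)=0$, there is $\tau'\in\mathcal A(E')$ with $n_{\tau'}\le n_\tau$ and $L(\beta,\tau')=0$.*

*(b) If $\tau'\in\mathcal A(E')$, $L(\beta,\tau')=0$ and $1-\beta<c/(n_{\tau'}\log C(\tau'))$, there is $\tau\in\mathcal A(E)$ of the same rank with $L(\beta,\tau)=0$.*

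*In both cases $|\kappa(\tau')-\kappa(\tau)|\le\log\operatorname{rd}E'+O(1)$.*

*Proof.* (a) All the $L(s,\tau\otimes\chi)$ are holomorphic at $\beta$, so $L(\beta,\tau_{E'})=0$. Take for $\tau'$ a cuspidal constituent of $\tau_{E'}$. The constituents are conjugate, so they have the same $L$-function.

(b) The Galois conjugates of $\tau'$ have the same $L$-function and conductor. By Corollary 4.1(a) with $\pi=\mathbf 1$, they all equal $\tau'$. Hence $\tau'=\tau_{E'}$ for some $\tau\in\mathcal A(E)$. One of the factors $L(s,\tau\otimes\chi)$ vanishes at $\beta$, and we replace $\tau$ by that twist.

In both cases $\kappa(\tau')$ is the average of $\kappa(\tau\otimes\chi)$ over $\chi$. Applying (F3) to $\tau\times\chi$ and to $(\tau\otimes\chi)\times\bar\chi$ gives
$$|\kappa(\tau\otimes\chi)-\kappa(\tau)|\le\kappa(\chi)+O(1).$$
By the conductor–discriminant formula, the average of $\kappa(\chi)$ is $\log\operatorname{rd}E'+O(1)$. $\square$

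### A small auxiliary field

The normal closure of a solvable extension can have exponentially large degree, so we use a smaller field.

**Lemma 5.2.** *Let $F/F_0$ be solvable of degree $h$. There is a field $B\supseteq F$ such that*
$$[B:F_0]\le h^4,\qquad\log\operatorname{rd}B\le4\log\operatorname{rd}F,$$
*and both $B/F$ and $B/F_0$ are towers of cyclic extensions of prime degree.*

*Proof.* Choose a chain $F_0\subset F_1\subset\dots\subset F_t=F$ that cannot be refined. Let $N_i$ be the normal closure of $F_i/F_{i-1}$. Its Galois group is a primitive solvable permutation group. By Seress's theorem [Se], such a group has a set of at most four points with trivial pointwise stabilizer. Thus $N_i$ is a compositum of at most four conjugates of $F_i$ over $F_{i-1}$.

Put $\Delta(E'/E)=\log\operatorname{rd}E'-\log\operatorname{rd}E\ge0$. For finite extensions $E',E''$ of $E$, the different of $E'E''/E''$ divides that of $E'/E$. Hence $\Delta(E'E''/E'')\le\Delta(E'/E)$.

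Let $B_0=F_0$ and $B_i=B_{i-1}N_i$. Since $B_{i-1}\supseteq F_{i-1}$, the extension $B_i/B_{i-1}$ is Galois and solvable, with
$$[B_i:B_{i-1}]\le[F_i:F_{i-1}]^4,\qquad\Delta(B_i/B_{i-1})\le4\Delta(F_i/F_{i-1}).$$
The extensions $FB_i/FB_{i-1}$ are also Galois and solvable. Take $B=B_t$. $\square$

### Proof of Theorem 3

(a) Starting from $\pi$, we ascend from $F$ to $B$ by Lemma 5.1(a), and then descend from $B$ to $F_0$ by Lemma 5.1(b). We must check the hypothesis of Lemma 5.1(b) at each descending step.

There are at most $8\log_2h$ steps in all. Every field $E$ on the way satisfies $\log\operatorname{rd}E\le\log\operatorname{rd}B\le4\kappa(\pi)$. Each step therefore changes $\kappa$ by $O(\kappa(\pi))$. So every representation $\tau$ reached has rank at most $n$ and satisfies
$$\kappa(\tau)\ll\kappa(\pi)\log2h.\tag{5.1}$$
Since $[B:F]\le h^3$ and $nh\le\log C$, it follows that
$$n_\tau\log C(\tau)\ll nh^3\log(2h)\log C\ll(\log C)^5.$$
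The hypothesis of Lemma 5.1(b) thus holds at every descending step if $c$ is small enough.

For the final representation $\tau\in\mathcal A(F_0)$, (5.1) gives
$$\log C(\tau)\le n[F_0:\mathbb Q]\,\kappa(\tau)\ll\frac{\log2h}h\log C.$$

(b) Either $1-\beta\ge c(\log C)^{-5}$, or (a) applies. In the second case, Corollary 4.1(b) over $F_0$ gives $1-\beta\ge C(\tau)^{-An}$.

(c) Again we may assume that (a) applies. Then $(C(\mathbf 1_{F_0})C(\tau))^{1+n_\tau}\le C^{An}$. Apply Theorem 2 over $F_0$ to the trivial representation, with $\min(1,\varepsilon/(An))$ in place of $\varepsilon$. $\square$

## 6. The value at 1

**Lemma 6.1.** *In the notation of §2, suppose that $L(s)=L(s,\pi\times\pi')$ is entire and has no zero in $|s-1|<r$, where $0<r\le1/\mathcal L$. Then for every $X\ge2$,*
$$\big|\log|L(1)|\big|\ll1+\log\frac1r+\frac{\mathcal L}{\log X}+mX.$$

*Proof.* Here $P=1$, so every $\omega\in\Omega$ is a zero of $L$. For $1<\sigma\le1+r$ we have $|\sigma-\omega|\ge r$, and hence $|1+r-\omega|\le2|\sigma-\omega|$. Thus
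$$0\le\Re\frac1{\sigma-\omega}\le4\,\Re\frac1{1+r-\omega}.$$
By (2.1) and (2.2), $|\Re\,L'/L(\sigma)|\ll1/r$ in this range. For $1+r\le\sigma\le1+1/\mathcal L$, Lemma 2.2 gives $|L'/L(\sigma)|\ll1/(\sigma-1)$. Integrating, we find
$$\log|L(1)|=\log|L(1+1/\mathcal L)|+O(1+\log(1/r)).$$

Now consider the Dirichlet series for $\log L(1+1/\mathcal L)$. By Lemma 2.2, the ideals of norm greater than $X$ contribute $O(\mathcal L/\log X)$. There are at most $dX$ prime-power ideals of norm at most $X$. By (F1), each contributes at most $n_\pi n_{\pi'}$ in absolute value. $\square$

### Proof of Theorem 4

Since $n\ge2$, the function $L(s,\pi)$ is entire. By (1.1), the twists $\pi|\cdot|^{i\gamma}$ with $|\gamma|\le1$ have conductor at most $C^2$. Apply Theorem 3(b) to these twists. It shows that Lemma 6.1 applies to $L(s,\pi)$ with $\mathcal L=2n\log C$ and with a radius $r$ satisfying
$$\log\frac1r\ll\log\log3C+n\,\frac{\log2h}h\log C.$$

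Write $\kappa=\kappa(\pi)$ and take $X=2\sqrt\kappa$. Then
$$\frac{\mathcal L}{\log X}+ndX\ll\frac{n\log C}{\log2\kappa}+\frac{\log C}{\sqrt\kappa}\ll\frac{n\log C}{\log2\kappa}.$$
Since $\kappa\le\log C$, the term $\log\log3C$ satisfies the same bound. This proves (1.2).

For the sequence $\pi_i$, the hypothesis says that $\kappa(\pi_i)\to\infty$.

In case (i), apply (1.2) with $F_0$ the fixed field of a Sylow subgroup of $\operatorname{Aut}F_i$ of largest order $h_i$. The extension $F_i/F_0$ is Galois and solvable of degree $h_i$. Since $|\operatorname{Aut}F_i|$ divides $\operatorname{lcm}(1,\dots,h_i)$, Chebyshev's estimate gives $h_i\gg\log|\operatorname{Aut}F_i|$. The right side of (1.2) therefore tends to zero, effectively.

In case (ii), use Theorem 3(c) in place of Theorem 3(b). Its one exceptional value is a fixed number less than $1$. So for each $\varepsilon>0$ we may choose $r$ with
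$$\log(1/r)\le\varepsilon\log C(\pi_i)+O_{F_0,n,\varepsilon}(1),$$
where the last constant is ineffective. Lemma 6.1 then gives
$$\limsup_{i\to\infty}\frac{\big|\log|L(1,\pi_i)|\big|}{\log C(\pi_i)}\ll\varepsilon.$$
Since $\varepsilon$ is arbitrary, the proof is complete. $\square$
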